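\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{tikz}
\usepackage{fullpage}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Conf}{\mathsf{Conf}}
\newcommand{\Bip}{\mathsf{Bip}}
\newcommand{\Down}{\mathsf{Down}}
\newcommand{\Up}{\mathsf{Up}}
\newcommand{\Red}{\mathsf{Red}}
\newcommand{\Cyl}{\mathsf{Cyl}}
\newcommand{\Seq}{\mathsf{Seq}}
\newcommand{\EG}{\mathsf{EG}}

\begin{document}

\title[The exact number of degree sequences]{The exact number of degree sequences, pairs of periodic paths, and a Cyclic Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
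We determine in closed form the generating function for the number of sorted degree sequences of simple graphs on $N$ vertices. We do the same for bipartite graphs with parts of given sizes, and in both cases for multigraphs with any fixed bound on the edge multiplicities. The proof reads a bipartite degree sequence as a sandpile configuration on $K_{m,n}$, and hence as a pair of periodic paths seen from a moving frame, in the manner of Aval, D'Adderio, Dukes and Le Borgne. A Cyclic Lemma counts the frames at which a certain potential is minimal. We deduce complete asymptotic expansions, which refine the results of Balister et al.\ (2023) and Bassan et al.\ (2024), and we show that the number of degree sequences satisfies no linear recurrence with polynomial coefficients.
\end{abstract}

\maketitle

\section{Introduction}

The degree sequence of a graph is the list of its vertex degrees in weakly decreasing order. Erd\H{o}s and Gallai~\cite{EG} characterized these sequences in 1960, but counting them has turned out to be harder. The numbers $G_N$ of degree sequences of simple graphs on $N=0,1,2,\ldots$ vertices begin
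$$1,\ 1,\ 2,\ 4,\ 11,\ 31,\ 102,\ 342,\ 1213,\ \ldots,$$
see \cite[A004251]{OEIS}. The version of the problem in which the degrees are not sorted was solved by Stanley~\cite{Sta}. The sorted version for tournaments, which goes back to MacMahon, was solved by Claesson, Dukes, Frankl\'in and Stef\'ansson~\cite{CDFS}.

The numbers $G_N$ themselves have been computed by exhaustive generation~\cite{RCES} and by recursions in several auxiliary parameters~\cite{Wang,BDGJS}. Following bounds of Burns~\cite{Burns}, Balister, Donderwinkel, Groenland, Johnston and Scott~\cite{BDGJS} proved that $G_N\sim C\,4^N/N^{3/4}$. Bassan, Donderwinkel and Kolesnik~\cite{BDK} then expressed $C$ through Walkup's numbers of plane trees~\cite{Wal}. To our knowledge, no closed form for the generating function was known. We prove that
\begin{multline}\label{eq:intro}
\sum_{N\geq 0}G_Nx^N=\frac14\left((1-4x)^{1/4}+(1-4x)^{-1/4}+\Big(\frac{1+2x}{1-2x}\Big)^{1/4}+\Big(\frac{1-2x}{1+2x}\Big)^{1/4}\right)\\
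\times\exp\Bigg(\sum_{N\geq1}\frac{x^N}{2N^2}\sum_{\delta\mid N}\phi(N/\delta)\binom{2\delta}{\delta}\Bigg),
\end{multline}
where $\phi$ is Euler's totient function.

The method comes from the sandpile model. Aval, D'Adderio, Dukes and Le Borgne~\cite{ADDL} encode a sorted configuration on $K_{m,n}$ by two periodic bi-infinite paths together with a frame, so that a toppling moves the frame and leaves the paths alone. A parameter which drifts linearly shows that all pairs of paths have the same number of stable frames. The extremal one among these is a parallelogram polyomino. We use this scheme without a sink. The slopes of the two paths, which differ slightly in \cite{ADDL}, then become equal. The drift takes place across the paths instead of along them, and the extremal frame is replaced by the minimizers of a potential.

In Section 2 we define this potential and factorize configurations at its minimizers. The product that we use is a form of Tyshkevich's composition of degree sequences~\cite{Tys}; see also \cite{EMT} for bipartite graphs. Cutting at the first and last minimum is the classical Wiener--Hopf argument for random walks~\cite[Ch.~XII]{Fel}.

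In Section 3 we prove the Cyclic Lemma (Lemma~\ref{lem:cyclic}) and deduce the generating function for bipartite degree sequences (Theorem~\ref{thm:bip}). The closest earlier results are the formula of \cite{CDFS} for tournaments and the enumeration of `graphical bridges' in \cite{BDK}, both of which rest on cyclic shifts and on multisets with a prescribed sum. The latter is, in another language, the specialization of Theorem~\ref{thm:bip} to simple graphs in which only the total number of vertices is recorded.

In Section 4 we pass to arbitrary graphs by reading a sequence from both of its ends. This way of reading, and a symmetry argument of Sparre Andersen type, are used for asymptotic purposes in \cite{BDGJS}, where the symmetry argument is taken from \cite{Burns}. Here we obtain an exact bijection, which accounts for the place where the two ends meet and for the parity of the sum. In Section 5 we evaluate the resulting series. This gives our main result, Theorem~\ref{thm:main}, which extends \eqref{eq:intro} to multigraphs of bounded multiplicity.

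Section 6 contains the asymptotic consequences. Among them is the exact order of the excess of even sums over odd sums, whose slow decay is remarked upon in \cite{BDGJS}.

An integer $r\geq1$ is fixed in all that follows. An \emph{$r$-graph} is a loopless multigraph in which any two vertices are joined by at most $r$ edges, so that $r=1$ is the case of simple graphs. From now on $G_N$ counts the degree sequences of $r$-graphs on $N$ vertices.

\section{A potential on sorted configurations of $K_{m,n}$}

In this section we describe bipartite degree sequences as the configurations whose potential is minimal at both corners of a rectangle, and we prove two unique factorization results.

\begin{Def}
A \emph{configuration of size $(m,n)$}, where $m,n\geq0$, is a pair $c=(a_1,\ldots,a_m;b_1,\ldots,b_n)$ of weakly increasing integer sequences. It is \emph{bounded} if $0\leq a_i\leq rn$ and $0\leq b_j\leq rm$ for all $i,j$. Its \emph{potential} is the function
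$$f_c(k,l)=\sum_{i=1}^k a_i+\sum_{j=1}^l b_j-rkl\qquad(0\leq k\leq m,\ 0\leq l\leq n),$$
and its \emph{level} is $h(c)=f_c(m,n)$.
\end{Def}

One may think of $a_i$ and $b_j$ as numbers of grains on the two sides of $K_{m,n}$, every edge being repeated $r$ times. The potential is determined by $f_c(0,0)=0$ and
\begin{equation}\label{eq:incr}
f_c(k,l)-f_c(k-1,l)=a_k-rl,\qquad f_c(k,l)-f_c(k,l-1)=b_l-rk.
\end{equation}
A \emph{minimizer} is a point at which the potential attains its global minimum. Let $\Conf$ be the set of bounded configurations of all sizes. We single out three of its subsets:
\begin{itemize}
\item $c\in\Down$ if $(m,n)$ is the only minimizer;
\item $c\in\Up$ if $(0,0)$ is the only minimizer;
\item $c\in\Bip$ if $(0,0)$ and $(m,n)$ are both minimizers, i.e.\ if $f_c\geq0$ and $h(c)=0$.
\end{itemize}
The empty configuration lies in all three. We write $\Bip_{m,n}$ for the elements of $\Bip$ of size $(m,n)$.

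Let $B_{m,n}$ be the number of pairs of sorted degree sequences of bipartite $r$-graphs with a first part of size $m$ and a second part of size $n$, and put $B(x,y)=\sum_{m,n\geq0}B_{m,n}x^my^n$.

\begin{Lem}\label{lem:gale}
We have $B_{m,n}=|\Bip_{m,n}|$.
\end{Lem}

\begin{proof}
By the integral max-flow min-cut theorem (see Gale~\cite{Gale}), non-negative integers $p_1,\ldots,p_m$ and $b_1,\ldots,b_n$ are the degrees of a bipartite $r$-graph if and only if $\sum p_i=\sum b_j$ and
$$\sum_{i\in I}p_i\leq\sum_{j\in J}b_j+r|I|(n-|J|)$$
for all sets of indices $I$ and $J$. Put $a_i=rn-p_i$ and sort both sequences. The equality becomes $h(c)=0$, and the inequality becomes $\sum_Ia_i+\sum_Jb_j\geq r|I||J|$. For given $|I|$ and $|J|$ it is strongest when $I$ and $J$ are initial segments, so the inequalities amount to $f_c\geq0$.
\end{proof}

The \emph{product} of $c'=(a';b')$ and $c''=(a'';b'')$ in $\Conf$, where $c'$ has size $(m',n')$, is
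$$c'c''=(a',\,a''+rn';\ b',\,b''+rm').$$
Here a comma is a concatenation and a constant is added to every entry. This makes $\Conf$ a monoid in which sizes add. From the definition of the potential,
\begin{equation}\label{eq:prod}
f_{c'c''}(w)=f_{c'}(w),\qquad f_{c'c''}\big((m',n')+w\big)=h(c')+f_{c''}(w),
\end{equation}
for $w$ in the rectangle of $c'$ and of $c''$ respectively. For $c\in\Bip$ let $\kappa(c)+1$ be the number of zeros of $f_c$. We call $c$ \emph{prime} if $\kappa(c)=1$.

\begin{Prop}\label{prop:fact}\
\begin{enumerate}
\item[(i)] The elements of $\Bip$ are exactly the products of primes. Each $c\in\Bip$ is such a product in a unique way, and it has $\kappa(c)$ factors.
\item[(ii)] The product is a bijection from $\Down\times\Bip\times\Up$ to $\Conf$.
\item[(iii)] There is a bijection from $\Down$ to $\Up$ which preserves the size and negates the level.
\end{enumerate}
\end{Prop}

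We need one lemma for the proof. A point $(k,l)$ is an \emph{intersection} of $c$ if
\begin{equation}\label{eq:inter}
a_k\leq rl\leq a_{k+1}\quad\text{and}\quad b_l\leq rk\leq b_{l+1},
\end{equation}
where an inequality is omitted when its index is out of range. Points are ordered componentwise.

\begin{Lem}\label{lem:chain}
Every minimizer is an intersection, and any two intersections are comparable.
\end{Lem}

\begin{proof}
By \eqref{eq:incr}, the inequalities \eqref{eq:inter} say that no neighbour of $(k,l)$ has a smaller potential. If $(k,l)$ and $(k',l')$ are intersections and $k<k'$, then $rl\leq a_{k+1}\leq a_{k'}\leq rl'$, so $l\leq l'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fact}]
For $c\in\Conf$, condition \eqref{eq:inter} says precisely that the two configurations
$$(a_1,\ldots,a_k;\,b_1,\ldots,b_l)\quad\text{and}\quad(a_{k+1}-rl,\ldots,a_m-rl;\ b_{l+1}-rk,\ldots,b_n-rk)$$
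are bounded. Hence the factorizations $c=c_1\cdots c_j$ correspond to the chains of intersections $(0,0)=z_0\leq\cdots\leq z_j=(m,n)$. By \eqref{eq:prod}, on the rectangle with corners $z_{i-1}$ and $z_i$ the potential is a translate of $f_{c_i}$ plus a constant. By Lemma~\ref{lem:chain} a minimizer of $f_c$ is comparable with every $z_i$, so it lies in one of these $j$ rectangles.

(i) The zeros of $f_c$, for $c\in\Bip$, are its minimizers and so form a chain of intersections. Cutting at all of them gives $\kappa(c)$ primes. Conversely, the potential of a product of primes is non-negative on the rectangles and vanishes there only at the points $z_i$. Since the rectangles contain all minimizers, the product is in $\Bip$ and the $z_i$ are all of its zeros. This also gives uniqueness.

(ii) The minimizers of $f_c$ form a chain. Cutting at the least and at the greatest gives factors in $\Down$, $\Bip$ and $\Up$. Conversely, for a product of three such factors, inspection of the three rectangles shows that $z_1$ is the least minimizer and $z_2$ is the greatest.

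(iii) Let $c^*=(rn-a_m,\ldots,rn-a_1;\ rm-b_n,\ldots,rm-b_1)$. This defines an involution of $\Conf$, and
$$f_{c^*}(k,l)=r(nk+ml-kl)-\sum_{i>m-k}a_i-\sum_{j>n-l}b_j=f_c(m-k,n-l)-h(c).$$
So it exchanges $\Down$ and $\Up$, and $h(c^*)=-h(c)$.
\end{proof}

If $\Pi(x,y)$ is the generating function of the primes by size, then Lemma~\ref{lem:gale} and part (i) give $B=1/(1-\Pi)$. Thus $\log B=\sum_{j\geq1}\Pi^j/j$, that is,
\begin{equation}\label{eq:log}
\log B(x,y)=\sum_{(m,n)\neq(0,0)}\lambda_{m,n}\,x^my^n,\qquad\text{where}\quad\lambda_{m,n}=\sum_{c\in\Bip_{m,n}}\frac1{\kappa(c)}.
\end{equation}

\section{A cyclic lemma counting bipartite degree sequences}

In this section we compute the numbers $\lambda_{m,n}$, with the following outcome.

\begin{Thm}\label{thm:bip}
We have $B(x,y)=\exp\big(\sum_{(m,n)\neq(0,0)}\lambda_{m,n}x^my^n\big)$, where
$$\lambda_{m,n}=\frac{r}{(rn+m)(rm+n)}\sum_{\delta\mid\gcd(m,n)}\phi(\delta)\binom{(rn+m)/\delta}{m/\delta}\binom{(rm+n)/\delta}{n/\delta}.$$
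\end{Thm}

Until the proof of this theorem we fix $m,n\geq1$ and put $g=\gcd(m,n)$.

\subsection{Moving a frame on a pair of periodic paths}

A \emph{periodic pair} $P=(a;b)$ consists of two weakly increasing integer sequences, indexed by $\ZZ$, such that
$$a_{i+m}=a_i+rn\quad\text{and}\quad b_{j+n}=b_j+rm.$$
We identify $P$ with its \emph{window} $(a_1,\ldots,a_m;b_1,\ldots,b_n)$. The windows are the configurations with $a_m-a_1\leq rn$ and $b_n-b_1\leq rm$, which is the compact range assumption of \cite{ADDL}. In particular, every bounded configuration of size $(m,n)$ is a window.

We draw $P$ as two monotone paths of period $(m,n)$. The red path has a horizontal step from $(i-1,a_i/r)$ to $(i,a_i/r)$ for every $i$. The green path has a vertical step from $(b_j/r,j-1)$ to $(b_j/r,j)$ for every $j$. The intersections, defined by \eqref{eq:inter}, are the points of $\ZZ^2$ that lie on both paths.

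Placing the \emph{frame} at $z=(k,l)\in\ZZ^2$ means taking $z$ as the new origin. The pair which is read from there is
$$P^z=\big((a_{k+i}-rl)_{i\in\ZZ};\ (b_{l+j}-rk)_{j\in\ZZ}\big).$$
For instance $P^{(-1,0)}$ has window $(a_m-rn,a_1,\ldots,a_{m-1};b_1+r,\ldots,b_n+r)$, so a step of the frame to the west topples a fullest vertex of the first part. We have $(P^z)^w=P^{z+w}$ and $P^{(m,n)}=P$. The frames therefore form the cylinder
$$\Cyl=\ZZ^2/\ZZ(m,n),$$
a group which acts on periodic pairs.

The potential of the window extends to a unique function $f_P$ on $\ZZ^2$ satisfying \eqref{eq:incr}. Lemma~\ref{lem:chain} holds for it with the same proof. Moreover
\begin{equation}\label{eq:cocycle}
f_P(z+w)=f_P(z)+f_{P^z}(w),
\end{equation}
since both sides agree at $w=(0,0)$ and have the same increments in $w$. Taking $z=(m,n)$ gives $f_P(w+(m,n))=f_P(w)+h(P)$, and taking $w=(m,n)$ then gives $h(P^z)=h(P)$. So the pairs of level $0$ are permuted by $\Cyl$, and their potentials are functions on $\Cyl$.

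Finally, put $\sigma(P)=a_1+\cdots+a_m$. This parameter plays the role of the cumulated position of \cite{ADDL}. We say that $P$ is \emph{reduced} if $h(P)=0$ and $0\leq\sigma(P)<rg$, and we let $\Red_{m,n}$ be the finite set of reduced pairs.

\subsection{An example with $m=n=2$}

Let $r=1$ and $m=n=2$, so that $g=2$. The pairs of level $0$ form three orbits. We list their elements in $\Bip_{2,2}$ and in $\Red_{2,2}$.
$$
\begin{array}{l|c|l}
\text{in }\Bip_{2,2}&\kappa&\text{in }\Red_{2,2}\\ \hline
(0,0;2,2),\ (0,2;1,1),\ (2,2;0,0),\ (1,1;0,2)&4&(0,0;2,2),\ (-1,1;1,3)\\
(0,1;1,2),\ (1,2;0,1)&4&(0,1;1,2)\\
(1,1;1,1)&1&(0,0;1,3),\ (-1,1;2,2)
\end{array}
$$
The third orbit is drawn in Figure~\ref{fig:pair}. In the second orbit the paths have the shorter period $(1,1)$, so each configuration is read at two frames. In every row the sum of $1/\kappa$ over the left entry is half the cardinality of the right entry. Hence $\lambda_{2,2}=5/2$.

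\begin{figure}[ht]
\begin{tikzpicture}[scale=1.05]
\draw[gray!50] (0,0) grid (4,4);
\draw[line width=2,red] (0,-0.4)--(0,1)--(2,1)--(2,3)--(4,3)--(4,4.4);
\draw[line width=2,green!60!black] (-0.4,0)--(1,0)--(1,2)--(3,2)--(3,4)--(4.4,4);
\foreach \x in {0,2,4}{\draw[fill=orange] (\x,\x) circle (0.12);}
\foreach \x in {0,1,2,3}{\draw[fill=white] (\x-0.09,\x+0.91) rectangle (\x+0.09,\x+1.09);}
\foreach \x/\y/\val in {0/0/0,1/0/1,2/0/2,3/0/5,4/0/8,0/1/1,1/1/1,2/1/1,3/1/3,4/1/5,0/2/2,1/2/1,2/2/0,3/2/1,4/2/2,0/3/5,1/3/3,2/3/1,3/3/1,4/3/1,0/4/8,1/4/5,2/4/2,3/4/1,4/4/0}{\node at (\x+0.25,\y+0.25) {\footnotesize$\val$};}
\end{tikzpicture}
\caption{The pair with window $(1,1;1,1)$ and its potential. The origin is the bottom left corner. Discs mark the minimizers, and squares mark the frames from which a reduced pair is read.\label{fig:pair}}
\end{figure}

\subsection{Counting frames and a Cyclic Lemma}

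\begin{Lem}[Cyclic Lemma]\label{lem:cyclic}
Let $P$ be a periodic pair of level $0$.
\begin{enumerate}
\item[(i)] There are exactly $g$ frames $z\in\Cyl$ such that $P^z\in\Red_{m,n}$.
\item[(ii)] The frames $z\in\Cyl$ such that $P^z\in\Bip_{m,n}$ are the minimizers of $f_P$. There is at least one, and for each such $z$ their number is $\kappa(P^z)$.
\end{enumerate}
Consequently $\lambda_{m,n}=|\Red_{m,n}|/g$.
\end{Lem}

The existence statement in (ii) is an instance of the known fact that every toppling class with as many grains as edges contains the indegree sequence of an orientation, see \cite{ABKS}. We need the multiplicities as well.

\begin{proof}
(i) A step of the frame to the east replaces $a_1$ by $a_1+rn$ in the sum $\sigma$, and a step to the north subtracts $r$ from each of its $m$ terms. Thus
$$\sigma(P^{(k,l)})=\sigma(P)+r(kn-lm).$$
The homomorphism $(k,l)\mapsto r(kn-lm)$ maps $\Cyl$ onto $rg\ZZ$. Its kernel is generated by $(m/g,n/g)$ and has $g$ elements. Exactly one element of $\sigma(P)+rg\ZZ$ lies in $[0,rg)$, and it is attained $g$ times.

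(ii) Each frame has a unique representative $(k,l)$ with $0\leq l<n$. For fixed $l$ the increments $a_k-rl$ tend to $\pm\infty$ as $k\to\pm\infty$, so $f_P(k,l)\to+\infty$ in both directions. Hence $f_P$ has a minimizer.

Let $z$ be a minimizer and write $P^z=(a';b')$. By \eqref{eq:cocycle}, $f_{P^z}\geq0$ on $\ZZ^2$. At $(1,0)$ this reads $a'_1\geq0$. At $(-1,0)$ it reads $a'_0\leq0$, that is, $a'_m\leq rn$. In the same way $b'_1\geq0$ and $b'_n\leq rm$. So the window of $P^z$ is bounded, and it lies in $\Bip_{m,n}$.

Conversely, suppose that $P^z\in\Bip_{m,n}$. By \eqref{eq:cocycle} we may replace $P$ by $P^z$ and assume that $z=(0,0)$. As the window is bounded, we have $a_0\leq0\leq a_1$ and $b_0\leq0\leq b_1$. So the origin is an intersection, and by periodicity so is every multiple of $(m,n)$. A minimizer in $\ZZ^2$ is comparable with all of these multiples, by Lemma~\ref{lem:chain}. It is therefore congruent modulo $(m,n)$ to a point of $[0,m]\times[0,n]$, where $f_P\geq0$. It follows that the minimum is $0$, that $z$ is a minimizer, and that the minimizers in $\Cyl$ are the classes of the $\kappa(P)+1$ zeros of $f_P$ in this rectangle. Among these only $(0,0)$ and $(m,n)$ are congruent, so there are $\kappa(P)$ classes.

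For the last statement, give the weight $1/\kappa(P^z)$ to each $(P,z)\in\Red_{m,n}\times\Cyl$ such that $P^z\in\Bip_{m,n}$. By (ii) the weights with a given $P$ add up to $1$. By (i) each $c\in\Bip_{m,n}$ occurs as $P^z$ exactly $g$ times, namely for those $z$ such that $c^{-z}$ is reduced. Hence $|\Red_{m,n}|=g\lambda_{m,n}$.
\end{proof}

The gain is that the two paths of a reduced pair are subject to no inequality involving both of them. They are linked only through the value of $\sigma$.

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
We use \eqref{eq:log}. If $n=0$, then $\Bip_{m,0}$ has a single element, with $\kappa=m$. The stated formula also gives $1/m$, because $\sum_{\delta\mid m}\phi(\delta)=m$. The case $m=0$ is symmetric, so let $m,n\geq1$.

Let $\alpha(s)$ be the number of weakly increasing sequences $(a_i)_{i\in\ZZ}$ with $a_{i+m}=a_i+rn$ and $a_1+\cdots+a_m=s$. Define $\beta(s)$ in the same way for $(b_j)$. Then
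$$|\Red_{m,n}|=\sum_{s=0}^{rg-1}\alpha(s)\,\beta(rmn-s).$$
The residues of $a_1,\ldots,a_m$ form a multiset of size $m$ in $\ZZ/rn\ZZ$. Every such multiset comes from a periodic sequence which is unique up to a shift of the indices, and a shift by one adds $rn$ to the sum. So $\alpha(s)$ is the number of these multisets whose sum is $s$ modulo $rn$.

This number is given by von Sterneck's classical formula, which we rederive. If $\zeta^{rn}=1$ and $\zeta$ has order $\delta$, then $\prod_{j=0}^{rn-1}(1-\zeta^jt)^{-1}=(1-t^\delta)^{-rn/\delta}$. The coefficient of $t^m$ in this series is $\frac{rn}{rn+m}\binom{(rn+m)/\delta}{m/\delta}$ if $\delta\mid m$, and $0$ otherwise. Averaging against $\zeta^{-s}$, and writing $o(\zeta)$ for the order of $\zeta$, we find
\begin{align*}
\alpha(s)&=\frac1{rn+m}\sum_{\zeta^{rn}=\zeta^m=1}\zeta^{-s}\binom{(rn+m)/o(\zeta)}{m/o(\zeta)},\\
\beta(rmn-s)&=\frac1{rm+n}\sum_{\chi^{rm}=\chi^n=1}\chi^{s}\binom{(rm+n)/o(\chi)}{n/o(\chi)}.
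\end{align*}
All these $\zeta$ and $\chi$ are $rg$-th roots of unity, so $\sum_{s=0}^{rg-1}(\chi/\zeta)^s$ is $rg$ if $\zeta=\chi$ and $0$ otherwise. The roots which occur in both sums are the $g$-th roots of unity, and for $\delta\mid g$ there are $\phi(\delta)$ of them of order $\delta$. Dividing by $g$, as prescribed by Lemma~\ref{lem:cyclic}, gives the formula.
\end{proof}

For $r=1$ the theorem gives $B_{n,n}=2,7,34,221$ for $n=1,2,3,4$, in agreement with \cite[A029894]{OEIS}.

\section{Reading a degree sequence from both ends}

In this section we reduce the enumeration of degree sequences to Theorem~\ref{thm:bip} and to two unconstrained counting problems.

Let $\Seq_N$ be the set of integer sequences $r(N-1)\geq d_1\geq\cdots\geq d_N\geq0$, where $\Seq_0$ consists of the empty sequence, and write $|d|=\sum d_i$. The theorem of Erd\H{o}s and Gallai~\cite{EG}, extended to all $r$ by Chungphaisan~\cite{Chu}, states that $d\in\Seq_N$ is the degree sequence of an $r$-graph if and only if $|d|$ is even and
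\begin{equation}\label{eq:EG}
\sum_{i\leq k}d_i\leq rk(k-1)+\sum_{i>k}\min(rk,d_i)\qquad(1\leq k\leq N).
\end{equation}
Let $\EG_N$ be the set of those $d\in\Seq_N$ which satisfy \eqref{eq:EG}. It has $G_N$ elements of even sum, and we let $H_N$ be the number of its elements of odd sum. We write $G(x)$ and $H(x)$ for the generating functions, and $\Seq$ and $\EG$ for the unions over all $N$.

For any integer sequence $d$ of length $N$, put $a_i(d)=r(N-1)-d_i$ and $b_j(d)=d_{N+1-j}$. We define its potential on a triangle:
$$f_d(k,l)=\sum_{i=1}^ka_i(d)+\sum_{j=1}^lb_j(d)-rkl\qquad(k,l\geq0,\ k+l\leq N).$$
When $d$ is weakly decreasing, the last sum in \eqref{eq:EG} is the minimum of $rk(N-k-l)+\sum_{j\leq l}b_j(d)$ over $0\leq l\leq N-k$. Therefore a sequence $d\in\Seq_N$ belongs to $\EG_N$ if and only if $f_d\geq0$. For $r=1$ this form of the inequalities is found in Koren~\cite{Kor}.

Given a configuration $c=(a;b)$ of size $(m,n)$ and a sequence $e$ of length $M$, put $N=m+M+n$ and
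$$c\circ e=\big(r(N-1)-a_1,\ldots,r(N-1)-a_m,\ \ e_1+rm,\ldots,e_M+rm,\ \ b_n,\ldots,b_1\big).$$
This is the formula for Tyshkevich's composition~\cite{Tys}. We apply it with a left factor which is not realized by any graph.

\begin{Prop}\label{prop:fold}
The map $(c,e)\mapsto c\circ e$ is a bijection from $\Down\times\EG$ to $\Seq$, and $|c\circ e|\equiv h(c)+|e|\pmod2$.
\end{Prop}

\begin{proof}
For any $c$ and $e$, the sequence $d=c\circ e$ has sum
$$|d|=rm(m-1)+2rmM+rmn-\sum a_i+\sum b_j+|e|,$$
which gives the congruence. It also satisfies $a_i(d)=a_i$ for $i\leq m$ and $a_{m+i}(d)=a_i(e)+rn$ for $1\leq i\leq M$. Likewise $b_j(d)=b_j$ for $j\leq n$ and $b_{n+j}(d)=b_j(e)+rm$ for $1\leq j\leq M$. Hence
\begin{equation}\label{eq:fold}
f_d(w)=f_c(w),\qquad f_d\big((m,n)+w\big)=h(c)+f_e(w),
\end{equation}
for $w$ in the rectangle of $c$ and in the triangle of $e$ respectively. Three things remain to be checked.

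(i) \emph{If $c\in\Down$ and $e\in\EG_M$, then $d\in\Seq_N$.} This is clear if $c$ is empty. Otherwise $m,n\geq1$, because a bounded configuration with $mn=0$ has zero potential. As $d_1\leq r(N-1)$ and $d_N\geq0$, we need only check monotonicity between the blocks. If $M\geq1$, then
$$r(N-1)-a_m\geq r(M-1)+rm\geq e_1+rm\quad\text{and}\quad e_M+rm\geq rm\geq b_n.$$
If $M=0$, then the assumption $c\in\Down$ gives
$$0>f_c(m,n)-f_c(m-1,n-1)=a_m+b_n-r(N-1),$$
so that $r(N-1)-a_m>b_n$.

(ii) \emph{The map is injective.} We show that $(m,n)$ is the least minimizer of $f_d$. Then $d$ determines $(m,n)$, and hence $c$ and $e$. By \eqref{eq:fold}, we have $f_d(m,n)=h(c)$ and $f_d(k,l)\geq h(c)$ for $(k,l)\geq(m,n)$. We also have $f_d(k,l)>h(c)$ for $(k,l)\leq(m,n)$ with $(k,l)\neq(m,n)$. It remains to treat the points which are not comparable with $(m,n)$.

Suppose that $k>m$ and $l<n$. The entry $d_{m+1}$ is $e_1+rm$ if $M\geq1$ and $b_n$ if $M=0$. In both cases $d_{m+1}\leq r(m+M)$, so $a_i(d)\geq r(n-1)\geq rl$ for all $i>m$. Thus
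$$f_d(k,l)=f_d(m,l)+\sum_{i=m+1}^k\big(a_i(d)-rl\big)\geq f_d(m,l)>h(c).$$
Suppose that $k<m$ and $l>n$. Then $b_{n+1}(d)$ is $e_M+rm$ if $M\geq1$ and $r(N-1)-a_m$ if $M=0$. In both cases it is at least $r(m-1)\geq rk$, and in the same way $f_d(k,l)\geq f_d(k,n)>h(c)$.

(iii) \emph{The map is surjective.} Given $d\in\Seq_N$, choose a minimizer $(m,n)$ of $f_d$ with $m+n$ as small as possible. Put
$$c=\big(a_1(d),\ldots,a_m(d);\,b_1(d),\ldots,b_n(d)\big),\qquad e=(d_{m+1}-rm,\ldots,d_{N-n}-rm).$$
Then $d=c\circ e$. By \eqref{eq:fold}, $(m,n)$ is the only minimizer of $f_c$, and $f_e\geq0$. The entries of $c$ are non-negative. By \eqref{eq:incr} we have $a_m<rn$ if $m\geq1$, and $b_n<rm$ if $n\geq1$. So $c$ is bounded and lies in $\Down$. The sequence $e$ is weakly decreasing. If its length $M$ is positive, then $f_e(1,0)\geq0$ and $f_e(0,1)\geq0$ say that $e_1\leq r(M-1)$ and $e_M\geq0$. So $e\in\EG$.
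\end{proof}

Consider the plain and the signed generating functions
$$D_\pm(x)=\sum_{N\geq0}\ \sum_{d\in\Seq_N}(\pm1)^{|d|}x^N,\qquad W_\pm(x)=\sum_{c\in\Conf}(\pm1)^{h(c)}x^{m+n},$$
where $(m,n)$ is the size of $c$. All roots of power series below are taken with constant term $1$.

\begin{Cor}\label{cor:fold}
We have $G(x)\pm H(x)=D_\pm(x)\sqrt{B(x,x)/W_\pm(x)}$.
\end{Cor}

\begin{proof}
Let $V_\pm=\sum_{c\in\Down}(\pm1)^{h(c)}x^{m+n}$. By Proposition~\ref{prop:fact}(iii), the same sum over $\Up$ is also $V_\pm$. The level is additive by \eqref{eq:prod}, so Proposition~\ref{prop:fact}(ii) gives $W_\pm=V_\pm^2\,B(x,x)$. Proposition~\ref{prop:fold} gives $D_\pm=V_\pm\cdot(G\pm H)$. Now eliminate $V_\pm$.
\end{proof}

\section{The generating function of degree sequences}

In this section we evaluate the series in Corollary~\ref{cor:fold}. Let $u=u(x)$ be the power series with $u(0)=0$ and $u(1-u)^r=x$, and let $v=u(x^2)$. Define
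$$U_+(x)=(1-u)^r\sqrt{\frac{1+(r-1)u}{1-(r+1)u}},\qquad U_-(x)=(1-v)^{r/2}\sqrt{\frac{1+(r-1)v}{1-(r+1)v}},$$
and
$$E(x)=\exp\Bigg(\sum_{N\geq1}T_N\frac{x^N}{N}\Bigg),\qquad T_N=\frac1{(r+1)N}\sum_{\delta\mid N}\phi(N/\delta)\binom{(r+1)\delta}{\delta}.$$
For $r=1$ the $T_N$ are Walkup's numbers~\cite{Wal}. Equivalently,
\begin{equation}\label{eq:EF}
\log E(x)=\sum_{k\geq1}\frac{\phi(k)}{k^2}F(x^k),\qquad\text{where}\quad F(x)=\sum_{N\geq1}\binom{(r+1)N}{N}\frac{x^N}{(r+1)N^2}.
\end{equation}

\begin{Thm}\label{thm:main}
We have $G\pm H=U_\pm E$. In particular, the degree sequences of $r$-graphs have the generating function
$$G(x)=\frac{U_+(x)+U_-(x)}{2}\,E(x).$$
For $r=1$ this is formula \eqref{eq:intro}.
\end{Thm}

The theorem will follow from two lemmas.

\begin{Lem}\label{lem:diag}
We have $B(x,x)=E(x)^2$.
\end{Lem}

\begin{proof}
Put $Q_{m,n}=\binom{rn+m}{m}\binom{rm+n}{n}$. Collecting the terms of Theorem~\ref{thm:bip} with a given $\delta$, we get
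$$\log B(x,x)=\sum_{\delta\geq1}\frac{\phi(\delta)}{\delta^2}\sum_{N\geq1}x^{\delta N}\sum_{m+n=N}\frac{r\,Q_{m,n}}{(rn+m)(rm+n)}.$$
Rothe's identity~\cite[(5.62)]{GKP} states that
$$\sum_{m+n=N}\frac{X}{X+Zm}\binom{X+Zm}{m}\binom{Y+Zn}{n}=\binom{X+Y+ZN}{N}.$$
With $X=Y=rN$ and $Z=1-r$ it gives $\sum_{m+n=N}Q_{m,n}/(rn+m)=\frac1{rN}\binom{(r+1)N}{N}$. By symmetry the same holds with $rm+n$ in the denominator. Since
$$\frac1{(rn+m)(rm+n)}=\frac1{(r+1)N}\Big(\frac1{rn+m}+\frac1{rm+n}\Big),$$
the innermost sum above equals $\frac2{(r+1)N^2}\binom{(r+1)N}{N}$. Compare this with \eqref{eq:EF}.
\end{proof}

\begin{Lem}\label{lem:alg}
We have $D_\pm/\sqrt{W_\pm}=U_\pm$.
\end{Lem}

\begin{proof}
We use the Lagrange--Good formula~\cite{Good}: if the series $y_i$ solve $y_i=x_i\Phi_i(\mathbf y)$, then
$$\sum_{\mathbf j}\mathbf x^{\mathbf j}\,[\mathbf t^{\mathbf j}]\Big(\Psi(\mathbf t)\prod_i\Phi_i(\mathbf t)^{j_i}\Big)=\frac{\Psi(\mathbf y)}{\det\big(I-(x_i\,\partial_k\Phi_i(\mathbf y))_{i,k}\big)}.$$
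Let $s,s'$ be integers. In one variable take $\Phi=(1-t)^{-r}$ and $\Psi=(1-t)^{-s-1}$. The solution is $u$ and the determinant is $1-ru/(1-u)$. In two variables take $\Phi_1=(1-t_2)^{-r}$, $\Phi_2=(1-t_1)^{-r}$, $\Psi=(1-t_1)^{-s-1}(1-t_2)^{-s'-1}$ and $x_1=x_2=x$. The solution is $(u,u)$ and the determinant is $1-r^2u^2/(1-u)^2$. We obtain
\begin{align}
\sum_{j\geq0}\binom{(r+1)j+s}{j}x^j&=\frac{(1-u)^{-s}}{1-(r+1)u},\label{eq:L1}\\
\sum_{i,j\geq0}\binom{i+rj+s}{i}\binom{j+ri+s'}{j}x^{i+j}&=\frac{(1-u)^{-s-s'}}{(1-(r+1)u)(1+(r-1)u)}.\label{eq:L2}
\end{align}
There are $\binom{A+L}{A}$ sorted sequences of length $A$ with entries in $[0,L]$. So $D_+$ is \eqref{eq:L1} with $s=-r$, and $W_+$ is \eqref{eq:L2} with $s=s'=0$. This proves the claim for the sign $+$.

If each such sequence is counted with the sign given by the parity of its sum, the total is $[t^A]\prod_{i=0}^L(1-(-1)^it)^{-1}$. This is $0$ if $A$ and $L$ are both odd, and $\binom{\lfloor A/2\rfloor+\lfloor L/2\rfloor}{\lfloor A/2\rfloor}$ otherwise. Hence the coefficients of $x^{2j}$ and $x^{2j+1}$ in $D_-$ are $\binom{(r+1)j-\lceil r/2\rceil}{j}$ and $\binom{(r+1)j}{j}$. By \eqref{eq:L1},
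$$D_-=\frac{S}{1-(r+1)v},\qquad\text{where}\quad S=(1-v)^{\lceil r/2\rceil}+x.$$

For $W_-$ write $m=2i+\iota$ and $n=2j+\iota'$ with $\iota,\iota'\in\{0,1\}$. If $rmn$ is odd, the configurations of size $(m,n)$ contribute $0$. Otherwise $h(c)\equiv\sum a_i+\sum b_j\pmod 2$, and they contribute
$$\binom{i+rj+\iota'\lfloor r/2\rfloor}{i}\binom{j+ri+\iota\lfloor r/2\rfloor}{j}x^{m+n}.$$
We apply \eqref{eq:L2} to each parity class and use $x^2(1-v)^{-r}=v$. This gives
$$W_-=\frac{1+2x(1-v)^{-\lfloor r/2\rfloor}+\epsilon v}{(1-(r+1)v)(1+(r-1)v)},$$
where $\epsilon=1$ if $r$ is even and $\epsilon=0$ if $r$ is odd. In both cases the numerator equals
$$(1-v)^{1-\epsilon}+2x(1-v)^{-\lfloor r/2\rfloor}+v=(1-v)^{-r}S^2.$$
So $S$ cancels from $D_-/\sqrt{W_-}$, and $U_-$ remains.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Substitute Lemmas~\ref{lem:diag} and~\ref{lem:alg} into Corollary~\ref{cor:fold}. When $r=1$ we have $1-2u=\sqrt{1-4x}$, and therefore
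$$U_+=\frac{(1-4x)^{1/4}+(1-4x)^{-1/4}}2,\qquad U_-^2=\frac{1+(1-4x^2)^{-1/2}}2=\frac14\left(\Big(\frac{1+2x}{1-2x}\Big)^{1/4}+\Big(\frac{1-2x}{1+2x}\Big)^{1/4}\right)^2.$$
This gives \eqref{eq:intro}.
\end{proof}

\begin{Ex}
For $r=1$ the two factors are
\begin{align*}
\tfrac12(U_++U_-)&=1+\tfrac12x^2+x^3+\tfrac{35}8x^4+\tfrac{27}2x^5+\tfrac{829}{16}x^6+\cdots,\\
E&=1+x+\tfrac32x^2+\tfrac52x^3+\tfrac{39}8x^4+\tfrac{83}8x^5+\tfrac{403}{16}x^6+\cdots,
\end{align*}
and their product is $1+x+2x^2+4x^3+11x^4+31x^5+102x^6+\cdots$. For $r=2$ we find $G(x)=1+x+3x^2+10x^3+50x^4+\cdots$.
\end{Ex}

\begin{Rem}
The coefficients of $E$ satisfy $NE_N=\sum_{k=1}^NT_kE_{N-k}$. Products, quotients and square roots of power series are computed by similar recurrences. So for fixed $r$ the whole list $G_0,\ldots,G_N$ is obtained in $O(N^2)$ arithmetic operations.
\end{Rem}

\section{Some asymptotic results}

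In this section we draw three consequences from Theorems~\ref{thm:bip} and~\ref{thm:main}. Put $\rho=r^r/(r+1)^{r+1}$. When $r=1$ we write $E(1/4)=e^\omega$, so that $\omega=\sum_{N}T_N/(N4^N)$ is the constant of \cite{BDK}.

\begin{Prop}\label{prop:asym}
As $N\to\infty$ there are complete asymptotic expansions
$$G_N+H_N\sim\rho^{-N}\sum_{j\geq0}C_j\,N^{-3/4-j/2},\qquad G_N-H_N\sim\rho^{-N}\sum_{j\geq0}C'_j\,N^{-5/2-j},$$
in which
$$C_0=\frac{E(\rho)}{\Gamma(1/4)}\Big(\frac{2r}{r+1}\Big)^{1/4}\Big(\frac r{r+1}\Big)^r,\qquad C'_0=\frac{E(\rho)\,U_-(\rho)}{\sqrt{2\pi r(r+1)}}.$$
For simple graphs,
$$G_N=\frac{e^\omega\,4^{N-1}}{\Gamma(1/4)N^{3/4}}\left(1-\frac{\Gamma(1/4)}{4\Gamma(3/4)\sqrt N}+O\Big(\frac1N\Big)\right),\qquad G_N-H_N\sim\frac{(3^{1/4}+3^{-1/4})\,e^\omega\,4^{N-1}}{\sqrt\pi\,N^{5/2}}.$$
\end{Prop}

The leading term of $G_N$ for $r=1$ is the result of \cite{BDGJS,BDK}. The proposition also shows that the proportion of even sums in $\EG_N$ exceeds $1/2$ by a quantity of exact order $N^{-7/4}$.

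\begin{proof}
Let $t=\sqrt{1-x/\rho}$. We apply the singular inversion theorem~\cite[Thm.~VI.6]{FS} to $u=x(1-u)^{-r}$. It shows that $u$ is analytic at every point of the disc $|x|\leq\rho$ other than $\rho$, and that near $\rho$ it is a convergent power series in $t$:
$$u=\frac1{r+1}-\sqrt{\frac{2r}{(r+1)^3}}\;t+O(t^2).$$
The coefficients of $u$ are positive, so $|u|<1/(r+1)$ at all other points of the disc. Hence $U_+$ is analytic at those points. Near $\rho$ it is $t^{-1/2}$ times a power series in $t$ with constant term $(\frac{2r}{r+1})^{1/4}(\frac r{r+1})^r$.

Lagrange inversion gives $xF'(x)=-\log(1-u)$. So $F$ is also analytic at those points, and $dF/dt=2t\log(1-u)/(1-t^2)$. Thus near $\rho$ we have a convergent series
\begin{equation}\label{eq:Fexp}
F=F(\rho)-\log\Big(\frac{r+1}r\Big)t^2+\frac23\sqrt{\frac2{r(r+1)}}\;t^3+\cdots.
\end{equation}
The function $U_-$ and the sum of the terms $k\geq2$ of \eqref{eq:EF} are analytic for $|x|<\sqrt\rho$, so near $\rho$ they are power series in $t^2$.

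It follows that $\rho$ is the only singularity of $U_\pm E$ in $|x|\leq\rho$. Near it, $U_+E$ is $t^{-1/2}$ times a power series in $t$. The product $U_-E$ is a power series in $t$ whose first odd term is $E(\rho)U_-(\rho)$ times the cubic term of \eqref{eq:Fexp}. By the transfer theorem~\cite[Thm.~VI.4]{FS} we may extract coefficients term by term. A power $(1-x/\rho)^{-\gamma}$ contributes $\rho^{-N}N^{\gamma-1}/\Gamma(\gamma)$ times an asymptotic series $1+O(1/N)$ in powers of $1/N$, and even powers of $t$ contribute nothing. Since $\Gamma(-3/2)=4\sqrt\pi/3$, we obtain both expansions and the values of $C_0$ and $C'_0$.

For $r=1$ we have $U_+E=\frac12e^\omega\big(t^{-1/2}+t^{1/2}+O(t^{3/2})\big)$. The last two formulas follow from $\Gamma(-1/4)=-4\Gamma(3/4)$ and $U_-(1/4)=\frac12(3^{1/4}+3^{-1/4})$.
\end{proof}

The next result rules out a whole class of simpler answers, among them algebraic and hypergeometric generating functions.

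\begin{Prop}
The sequence $(G_N)$ satisfies no non-trivial linear recurrence with polynomial coefficients.
\end{Prop}

\begin{proof}
Suppose that it does, so that $G$ is D-finite. Algebraic series are D-finite, and so are products of D-finite series~\cite[\S6.4]{EC2}. Therefore $E=2G/(U_++U_-)$ satisfies a linear differential equation with polynomial coefficients.

The ratio of consecutive coefficients of $F$ is a rational function of $N$ with limit $1/\rho$. So $F(x)/x$ is a hypergeometric series in $x/\rho$ with radius of convergence one, and $F$ continues analytically to $\mathbb C\setminus[\rho,\infty)$. For an integer $p\geq2$ let $x_p=\rho^{1/p}e^{2\pi i/p}$. If $x$ lies on the segment $[0,x_p]$, then $x^k\in[\rho,\infty)$ only for $k=p$ and $x=x_p$. Also $F(x^k)=O(|x|^k)$ as $k\to\infty$. So the terms $k\neq p$ of \eqref{eq:EF} add up to a function which is analytic near the whole segment, and $E$ continues analytically along $[0,x_p)$.

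Let $x\to x_p$ along the segment. By \eqref{eq:Fexp}, $E$ has a finite non-zero limit while $(\log E)''$ is unbounded. So $E$ cannot be continued through $x_p$. Each of the infinitely many points $x_p$ must then be a zero of the leading coefficient of the differential equation, which is impossible.
\end{proof}

We end with the bipartite case.

\begin{Prop}
Let $m,n\to\infty$ in such a way that $m/n$ has a finite positive limit. Put $p=m/(rn+m)$ and $q=n/(rm+n)$, and let $\xi_0$ and $\eta_0$ be the limits of $\xi=p(1-q)^r$ and $\eta=q(1-p)^r$. Then $B(\xi_0,\eta_0)$ is finite and
$$B_{m,n}\sim\frac{r\,B(\xi_0,\eta_0)}{(rn+m)(rm+n)}\binom{rn+m}{m}\binom{rm+n}{n}.$$
In particular, for simple graphs $B_{n,n}\sim e^{2\omega}\,16^n/(4\pi n^3)$.
\end{Prop}

\begin{proof}
Write $z=(m,n)$. For $w=(k,l)\neq(0,0)$ with $k,l\geq0$, put $|w|=k+l$ and $\mu(w)=\lambda_{k,l}\,\xi^k\eta^l$. The quantity
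$$\nu(w)=Q_{k,l}\,\xi^k\eta^l=\binom{rl+k}{k}p^k(1-p)^{rl}\cdot\binom{rk+l}{l}q^l(1-q)^{rk}$$
is a product of two binomial probabilities, each with at least $|w|$ trials. As $p$ and $q$ stay away from $0$ and $1$, we have $\nu(w)=O(1/|w|)$, and $\xi,\eta\leq\tau$ for a constant $\tau<1$. Here and below the bounds are uniform in $z$. For a common divisor $\delta\geq2$ of $k$ and $l$,
$$Q_{k/\delta,l/\delta}\,\xi^k\eta^l=\nu(w/\delta)\,(\xi^k\eta^l)^{1-1/\delta}\leq\tau^{|w|/2}.$$
Theorem~\ref{thm:bip} therefore gives, for some constant $K$,
\begin{equation}\label{eq:mu}
\mu(w)=\frac{r\,\nu(w)}{(rl+k)(rk+l)}+O(\tau^{|w|/2})\leq K|w|^{-3}.
\end{equation}
This bound is summable over $w$, so $\Lambda=\sum_w\lambda_{k,l}\,\xi_0^k\eta_0^l=\log B(\xi_0,\eta_0)$ is finite.

For fixed $w$, both probabilities in $\nu(z-w)$ are evaluated within $O(1)$ of their means. By the local de Moivre--Laplace theorem, $\mu(z)$ is of exact order $|z|^{-3}$ and $\mu(z-w)/\mu(z)\to1$. Expanding the exponential in Theorem~\ref{thm:bip} gives
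$$\frac{B_{m,n}}{\lambda_{m,n}}=\sum_{j\geq1}\frac1{j!}\sum_{w_1+\cdots+w_j=z}\frac{\mu(w_1)\cdots\mu(w_j)}{\mu(z)}.$$
Index a term by $j$, by the first position $i$ at which $|w_i|$ is largest, and by the remaining $j-1$ vectors. Since $|w_i|\geq|z|/j$, the term is at most a constant times $\frac{j^3}{j!}\prod_{i'\neq i}K|w_{i'}|^{-3}$. This bound is summable and independent of $z$. Each fixed index occurs for all large $z$, and for it $\mu(w_i)/\mu(z)\to1$. By dominated convergence,
$$\frac{B_{m,n}}{\lambda_{m,n}}\longrightarrow\sum_{j\geq1}\frac{j\,\Lambda^{j-1}}{j!}=B(\xi_0,\eta_0).$$
Together with \eqref{eq:mu} at $w=z$, this is the stated formula. For $r=1$ and $m=n$ we have $\xi_0=\eta_0=1/4$, and $B(1/4,1/4)=e^{2\omega}$ by Lemma~\ref{lem:diag}.
\end{proof}

\end{document}
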